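\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PSD}{\mathbb S_+}
\newcommand{\ksdp}{\kappa^{\mathrm{sdp}}}
\newcommand{\knn}{\kappa^{\mathrm{nn}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\title{Small-Size Semidefinite Approximation of Explicit Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

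\begin{abstract}
How well can a semidefinite program of a given size approximate a norm? For approximation by forms, Li showed
that the cross-polytope is a worst case at every degree. That body has a linear lift of size $2d$, so it is no
obstacle to semidefinite programming. We give an explicit polytope $K_d\subset\R^d$ that is a worst case for
both models, up to logarithmic factors. If $\ksdp_r$ is the least distortion achieved by a projection of a
spectrahedron of size $r$, then
\[
 \frac{c}{\ln^2d}\sqrt{\frac d{\ln r}}
 \le\ksdp_r(K_d)\le\sup_K\ksdp_r(K)
 \le C\sqrt{\frac{d\ln d}{\ln r}},
 \qquad 8(d+1)\le r\le e^d .
\]
For each constant distortion, we also give explicit $\pm1$ polytopes that require the optimal size
$2^{\Omega(d)}$.

The lower bounds come from one general theorem: on a product space, a norm with a semidefinite lift of size $r$
lies between two polynomials of degree $O(\log r)$ whose means agree with its own up to a logarithmic factor.
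Hence bounded independence fools every such norm. The main step shows that, after noise, a bounded positive
semidefinite matrix function has a square root with exponentially small high-degree part.

The obstruction does not depend on computational hardness. We exhibit norms computable in polynomial time that
no semidefinite program of size $\exp(cd^{\varepsilon})$ approximates within
$cd^{1/4-\varepsilon/2}/\ln d$. The same example gives explicit linear matroids with semidefinite extension
complexity $\exp(\Omega(\sqrt d/\ln^2d))$.
\end{abstract}

\section{Introduction}\label{sec:intro}

By John's theorem, an ellipsoid approximates any symmetric convex body in $\R^d$ within the factor $\sqrt d$.
Barvinok and Veomett~\cite{BV} asked how much better one can do with other sets whose membership problem is
easy. They considered algebraic hypersurfaces, projections of polytopes, and sections of the positive
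semidefinite cone. Projections of such sections, called \emph{shadows} below, include ellipsoids, all linear
extended formulations, and every level of the sum-of-squares hierarchy. We ask: \emph{which bodies have no
good small shadow, and is it enough that the norm be easy to compute?}

We write $\ksdp_r(K)$ for the least $D$ such that $K\subseteq Q\subseteq DK$ for a shadow $Q$ defined by
$r\times r$ matrices. We write $\knn_t(K)$ for the least distortion achieved by the $2t$-th root of a
nonnegative form of degree $2t$.

\paragraph{The universal curve and the missing explicit body.}
Barvinok~\cite{B03,B14} proved that every symmetric body satisfies
\[
 \knn_t(K)\le C\sqrt{d/t},\qquad \ksdp_r(K)\le C\sqrt{d\ln d/\ln r}
\]
in the natural ranges of $t$ and $r$. Li~\cite{Li} showed that the cross-polytope attains the first bound for
all $t\le d$. For the second bound, the cross-polytope is as easy as possible.

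Counting shows that some bodies are hard for all small lifts~\cite{Rot,BDP,LRT}, but it does not identify one.
For specific problems, the method of Lee, Raghavendra and Steurer~\cite{LRS} gives only quasi-polynomial lower
bounds on the size of a constant-factor approximation.

\paragraph{The size law.}
We close this gap up to logarithmic factors.

\begin{theorem}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:matroid}]
\leavevmode
\begin{enumerate}
\item There is an explicit polytope $K_d\subset\R^d$ with $\ksdp_r(K_d)=\sqrt{d/\ln r}$ and
$\knn_t(K_d)=\sqrt{d/t}$, up to powers of $\ln d$, for all $8(d+1)\le r\le e^d$ and $t\le d$.
\item There are norms on $\R^d$, computable in polynomial time, for which every shadow of polynomial size has
distortion at least $d^{1/4-o(1)}$. Polynomial distortion persists up to stretched-exponential size.
\end{enumerate}
\end{theorem}

Thus semidefinite programming is not a universal model for efficiently computable convex bodies, even when
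polynomially large errors are allowed.

\paragraph{How the obstruction is isolated.}
A form of degree $2t$ has the same mean on independent and on $2t$-wise independent inputs. This gives a simple
way to prove lower bounds for forms. A small lift does not yield a low-degree form, as the cross-polytope shows.
We prove that it does yield low-degree polynomials \emph{on average}, and this is enough.

A lift assigns a positive semidefinite matrix $A(x)$ to each input $x$. The dependence on $x$ is arbitrary.
Applying noise and discarding high degrees preserves the linear constraints of the lift, but it may destroy
positivity. We show that positivity survives up to an exponentially small error, which is itself bounded by a
low-degree polynomial. To do so, we build a square root of the noisy matrix one coordinate at a time, and
control it by a Schatten norm whose exponent is close to $1$.

\paragraph{How the hard bodies emerge.}
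It remains to find a norm that is small on a $k$-wise independent distribution and large on independent
inputs. The convex hull of a small $k$-wise independent set has this property. For an efficiently computable
example we use a linear matroid on $\F_q^2$, in which the graph of a low-degree polynomial has small rank and
the graph of a random function has large rank. In outline:
\[
\begin{array}{ccccc}
\text{lift of size }r&\xrightarrow{\ \text{noise}\ }&\text{nearly low-degree square}
 &\xrightarrow{\ \text{truncate}\ }&\text{polynomial sandwich},\\[2mm]
\text{linear code}&\xrightarrow{\ \text{sample}\ }&k\text{-wise independent points}
 &\xrightarrow{\ \text{compare means}\ }&\text{lower bound}.
\end{array}
\]

\paragraph{Related work and scope.}
The idea of converting an arbitrary lift into a low-degree object is due to Chan, Lee, Raghavendra and
Steurer~\cite{CLRS} for linear programs, and to~\cite{LRS} for semidefinite programs. The degree obtained
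in~\cite{LRS} is polynomial in the inverse error. Ours is logarithmic in the inverse error, and this is what
allows large distortion and large size together. Kothari, Meka and Raghavendra~\cite{KMR} obtained
stretched-exponential bounds for approximation by linear programs. Our Schatten-norm induction is in the
spirit of the matrix hypercontractive inequality of Ben-Aroya, Regev and de Wolf~\cite{BRW}.

An exponential lower bound for exact semidefinite lifts of the perfect matching polytope was announced by OpenAI
in 2026. As we recall it, that argument also smooths positive matrix functions on a product space through their
square roots. We have not compared the two arguments in detail and claim no priority for that general idea.
Nothing below relies on that work. The matching polytope has polynomial-size approximations within every
constant factor greater than one, so it cannot give the results proved here.

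Rothvoss~\cite{Rot} proved by counting that some matroid polytopes have exponential linear extension
complexity; the problem of finding explicit ones is discussed by G\"o\"os, Jain and Watson~\cite{GJW}. Our
matroid is the interpolation step of Sudan's list decoder~\cite{Sud}. Graphs of polynomials also underlie the
monotone circuit bounds of Andreev and of Alon and Boppana~\cite{AB}. Reed--Solomon decoding was used to defeat
low-degree tests in~\cite{HW,BHJK}. The connection between low-degree tests and sum-of-squares lower bounds was
developed in~\cite{HKPRSS}; see~\cite{KWB} for a survey. To the best of our knowledge, the sandwich theorem and
the approximation lower bounds below are new.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the two models, and Section~\ref{sec:results} states the results.
Section~\ref{sec:lower} proves the sandwich theorem. Section~\ref{sec:bodies} constructs the hard bodies, and
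Section~\ref{sec:discussion} discusses what remains open. Appendix~\ref{app:proofs} contains two standard
lemmas, the assembly of the size law, and the application to tensors.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic notation.}
The letters $c,C$ denote positive absolute constants, which may change between occurrences. A \emph{body} is an
origin-symmetric compact convex set $K\subset\R^d$ with nonempty interior. Its norm is $\|\cdot\|_K$ and its
polar is $K^\circ$. The cone of real positive semidefinite $r\times r$ matrices is $\PSD^r$.

\paragraph{Two approximation models.}
A \emph{shadow of size $r$} is a set $\pi(\PSD^r\cap\mathcal L)$, where $\mathcal L$ is an affine subspace and
$\pi$ is an affine map. A polytope with $r$ vertices, or with $r$ facets, is a shadow of size $r$. Define
\begin{align*}
 \ksdp_r(K)&=\inf\{D:\ K\subseteq Q\subseteq DK\text{ for a shadow $Q$ of size }r\},\\
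 \knn_t(K)&=\inf\{D:\ \|\cdot\|_K^{2t}\le p\le D^{2t}\|\cdot\|_K^{2t}\text{ for a form $p$ of degree }2t\}.
\end{align*}
Both quantities are at least $1$, and the first is nonincreasing in $r$.

\paragraph{Slack matrices.}
A finite nonnegative matrix $S$ has \emph{psd rank} at most $r$ if $S(i,j)=\tr(A_iB_j)$ with
$A_i,B_j\in\PSD^r$. Transposition and nonnegative row scaling do not increase psd rank. The next two lemmas are
standard~\cite{GPT,BDP,LRS}; we include proofs in Appendix~\ref{app:proofs}.

\begin{lemma}[Factorization]\label{lem:factor}
Suppose $\min\{\ksdp_r(K),\ksdp_r(K^\circ)\}<D$. For finitely many $u_i\in K$ and $\xi_j\in K^\circ$, the matrix
$D-\ip{u_i}{\xi_j}$ has psd rank at most $r+1$.
\end{lemma}

\begin{lemma}[Normalization]\label{lem:normal}
A finite matrix with entries in $[0,1]$ and psd rank at most $r$ has a factorization of size $r$ with
$A_i\preceq I$ and $\tr B_j\le r$.
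\end{lemma}

\paragraph{Polynomials on a product space.}
Let $\Omega$ be a set of $q\ge2$ points, and let $X$ be uniform on $\Omega^n$. Expectations and $L_s$ norms
refer to $X$ unless another variable is shown. Matrix values are measured in the Hilbert--Schmidt norm.

Fix a real orthonormal basis $\phi_0=1,\phi_1,\dots,\phi_{q-1}$ of $L_2(\Omega)$. For
$\alpha\in\{0,\dots,q-1\}^n$, put $\phi_\alpha(x)=\prod_i\phi_{\alpha_i}(x_i)$, and let $|\alpha|$ be the number
of nonzero entries. For a scalar, vector or matrix function $g=\sum_\alpha g_\alpha\phi_\alpha$, set
\[
 g^{\le L}=\sum_{|\alpha|\le L}g_\alpha\phi_\alpha,\qquad
 T_\rho g=\sum_\alpha\rho^{|\alpha|}g_\alpha\phi_\alpha .
\]
For $0\le\rho\le1$, the noise operator $T_\rho$ keeps each coordinate with probability $\rho$ and otherwise
resamples it. We call $g$ a \emph{polynomial of degree at most $L$} if $g=g^{\le L}$. Equivalently, $g$ is a sum
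of functions of at most $L$ coordinates each. Degrees are therefore subadditive under products.

A map $V(x)=\sum_iv_i(x_i)$ into $\R^d$ is called \emph{additive}. A random point $Y\in\Omega^n$ is
\emph{$k$-wise independent} if any $k$ of its coordinates are independent and uniform. Then $\E g(Y)=\E g(X)$
whenever $g$ has degree at most $k$.

\begin{fact}[Bourgain~\cite{Bou}; see {\cite[Ch.~10]{OD}}]\label{fact:bourgain}
For $1<s<\infty$ there is a constant $b_s$, independent of $n$ and $q$, such that
$\|g^{\le L}\|_s\le b_s^L\|g\|_s$ for all real functions $g$ and all $L\ge1$.
\end{fact}

The same bound holds for matrix functions. Indeed, apply it to $\ip gZ$ for a standard Gaussian matrix $Z$,
raise to the power $s$, and average over $Z$.

\paragraph{Barvinok's baseline.}
We use the following theorem for the upper bound only.

\begin{fact}[{\cite[Thm.~1.1]{B14}}]\label{fact:barvinok}
Let $D>1$ and $t\ge1$ satisfy $(D-\sqrt{D^2-1})^t+(D+\sqrt{D^2-1})^t\ge6\binom{d+t}t^{1/2}$. For every body
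$K\subset\R^d$ there is a polytope $P$ with at most $8\binom{d+t}t$ vertices and $P\subseteq K\subseteq DP$.
\end{fact}

\section{Main results}\label{sec:results}

We first state the size law, then the general theorem behind it, and then two further applications.

\subsection{The extremal polytope}

A \emph{code polytope} is the convex hull of a binary linear code, written in $\{\pm1\}^d$. We call a family of
code polytopes \emph{explicit} if generator matrices can be computed in time polynomial in $d$.

\begin{theorem}[Size law]\label{thm:main}
There are explicit symmetric code polytopes $K_d\subset\R^d$, $d\ge2$, such that for $8(d+1)\le r\le e^d$,
\[
 \frac{c}{\ln^2d}\sqrt{\frac d{\ln r}}
 \ \le\ \ksdp_r(K_d)\ \le\ \sup_{K\subset\R^d}\ksdp_r(K)
 \ \le\ C\sqrt{\frac{d\ln d}{\ln r}} .
\]
The same polytopes satisfy $\knn_t(K_d)\ge\frac c{\ln d}\sqrt{d/t}$ for all $t\ge1$.
\end{theorem}

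\begin{proof}[Proof idea]
The convex hull of a dual BCH code is hard at one scale of $\ln r$. A product over dyadic scales is hard at all
of them.
\end{proof}

At constant distortion, no logarithm is lost in the exponent.

\begin{theorem}[Optimal exponent]\label{thm:linear}
For every $D\ge1$ there are $\delta>0$ and explicit symmetric code polytopes $K\subset\R^d$, for infinitely many
$d$, such that $\ksdp_r(K)>D$ whenever $r\le e^{\delta d}$.
\end{theorem}

This is optimal apart from the value of $\delta$, since a code polytope has at most $2^d$ vertices.

\subsection{The lower bound, in low degree}

\begin{theorem}[Polynomial sandwich]\label{thm:sandwich}
There is an absolute constant $C_1$ with the following property. Let $K$ be a body with
$\min\{\ksdp_r(K),\ksdp_r(K^\circ)\}<D$. Let $V:\Omega^n\to\R^d$ be additive, and let $k$ be an integer with
$C_1\ln(Drnq)\le k\le n$. Put
\[
 f(x)=\|V(x)\|_K,\qquad \ell=\ln(enq/k).
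\]
Then there are polynomials $p_-,p_+$ of degree at most $k$ such that $p_-\le f\le p_+$ at every point of
$\Omega^n$, and
\[
 \E p_-\ge\frac{\E f}{C_1D\ell},\qquad
 \E p_+\le C_1D\ell\,\E f,\qquad
 \|p_+\|_2\le C_1D\ell\,\|f\|_2 .
\]
\end{theorem}

In particular, if $K$ is itself a shadow of size $r$, then $O(\log(rnq))$-wise independence determines
$\E\|V\|_K$ up to a factor $O(\ell)$. We mostly use the theorem through the following criterion, which treats
shadows and forms together.

\begin{corollary}[Distortion criterion]\label{cor:criterion}
Let $K$ be a body, let $V:\Omega^n\to\R^d$ be a nonzero additive map, and let $Y$ be $k$-wise independent, with
$2\le k\le n$. Put
\[
 \Gamma=\frac{\E\|V(X)\|_K}{\max\|V(Y)\|_K},
\]
where the maximum is over the support of $Y$.
\begin{enumerate}
\item If $r\ge nq$ and $3C_1\ln r\le k$, then $\ksdp_r(K)$ and $\ksdp_r(K^\circ)$ are at least
$\Gamma/(C_1\ln(enq/k))$.
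\item If $2t\le k$, then $\knn_t(K)\ge\Gamma$.
\end{enumerate}
\end{corollary}

The main ingredient is a statement about arbitrary positive matrix functions.

\begin{theorem}[Noise creates a low-degree square root]\label{thm:root}
Let $0<\tau\le1/3$, let $1\le L\le n$, and put $\rho=\tau^4/(2\ln(enq/L))$. For every $A:\Omega^n\to\PSD^r$ with
$A\preceq I$, there is a matrix function $F$ with $r$ rows such that
\[
 T_\rho A=FF^\top,\qquad \|F-F^{\le L}\|_2^2\le r\,(e\tau^2)^L .
\]
\end{theorem}

\begin{proof}[Proof idea]
In one coordinate, take the square root of the noisy matrix and stack its Fourier coefficients, enlarging the
nonconstant ones by $1/\tau$. The Gram matrix of the stack has Schatten $p$-norm no larger than that of the
original function. It is positive semidefinite, so the step can be repeated in the next coordinate. For $p$
close to $1$, the final Schatten bound controls the trace at each degree.
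\end{proof}

\subsection{A norm computable in polynomial time}

Let $q$ be prime and $2\le k\le q/2$. Put $J=\lfloor\sqrt{q/(2k)}\rfloor$ and $H=kJ$. Assign to each point
$(a,b)\in\F_q^2$ the vector
\[
 (a^ib^j)_{0\le i<H,\ 0\le j<J}\in\F_q^{HJ}.
\]
These vectors define a linear matroid $\mathcal M_{q,k}$ on $d=q^2$ elements. Let $K_{q,k}\subset\R^d$ be the
unit ball of
\begin{equation}\label{eq:matroidnorm}
 \|w\|=\max\Big\{\sum_{z\in U}|w_z|:\ U\subseteq\F_q^2\text{ is independent in }\mathcal M_{q,k}\Big\}.
\end{equation}
The matroid has no loops, so this is a norm. The greedy algorithm, with Gaussian elimination as its independence
test, evaluates it exactly in polynomial time, uniformly in $k$.

\begin{theorem}[Easy to compute, hard to lift]\label{thm:matroid}
For $d\le r\le e^{ck}$ and $2t\le k$,
\[
 \min\{\ksdp_r(K_{q,k}),\ksdp_r(K_{q,k}^\circ)\}\ge\frac{c\,d^{1/4}}{\sqrt k\,\ln d},
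 \qquad
 \knn_t(K_{q,k})\ge\frac{c\,d^{1/4}}{\sqrt k}.
\]
Moreover, there is an absolute constant $c_2>0$ such that, for large $q$ and $k=\lfloor c_2q/\ln^2q\rfloor$,
every representation of the independence polytope of $\mathcal M_{q,k}$ as a shadow has size at least
$\exp(c\sqrt d/\ln^2d)$.
\end{theorem}

The choice $k=\lceil d^\varepsilon\rceil$, with $0<\varepsilon<1/2$ and $d$ large, gives the statement in the
abstract. The choice $k=\lceil\ln^2d\rceil$ gives distortion $d^{1/4-o(1)}$ for every polynomial size.

\subsection{Extension to tensor norms}

The $L_2$ bound in Theorem~\ref{thm:sandwich} makes exact $k$-wise independence unnecessary. It is enough that
the degree-$k$ part of the density of $Y$ have small $L_2$ norm, which is the usual low-degree test in
statistics. As an example, let $B_N\subset\R^{N\times N\times N}$ be the unit ball of the injective norm
$\|T\|=\max\ip T{u\otimes v\otimes w}$, the maximum being over Euclidean unit vectors.

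\begin{theorem}[Injective norm]\label{thm:tensor}
For $N\ge2$ and $r\ge N^3$,
\[
 \ksdp_r(B_N)\ge\frac c{\ln N}\Big(\frac N{\ln r}\Big)^{1/4}.
\]
\end{theorem}

\section{The obstruction: from a lift to a polynomial}\label{sec:lower}

We first construct the square root. We then show that truncation nearly preserves positivity, and apply this to
the slack matrix of the norm and to its transpose.

Two standard matrix facts are used for $1<p\le2$. The function $Z\mapsto\tr Z^p$ is convex and continuously
differentiable on the positive semidefinite cone, with gradient $pZ^{p-1}$. The map $Z\mapsto Z^{p-1}$ is
operator monotone, by the L\"owner--Heinz theorem.

\subsection{Taking a square root in one coordinate}

For $\omega\in\Omega$, define the column vector
$\chi(\omega)=(1,\tau\phi_1(\omega),\dots,\tau\phi_{q-1}(\omega))^\top$.

\begin{lemma}\label{lem:one}
Let $1<p\le2$, $0<\tau<1$ and $0<\rho\le\tau^4(p-1)/2$. For every $A:\Omega\to\PSD^m$ there is a matrix
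$\widetilde A\in\PSD^{qm}$ such that
\[
 (\chi(\omega)\otimes I_m)^\top\widetilde A\,(\chi(\omega)\otimes I_m)=T_\rho A(\omega)
 \quad(\omega\in\Omega),
 \qquad
 \tr\widetilde A^p\le\E\tr A^p .
\]
\end{lemma}

\begin{proof}
Put $\bar A=\E A$ and $A_s=\bar A+s(A-\bar A)$ for $0\le s\le1$, so that $T_\rho A=A_\rho$. Expand the positive
square root as
\[
 F(\omega)=A_\rho(\omega)^{1/2}=\sum_{a=0}^{q-1}\phi_a(\omega)F_a .
\]
The coefficients $F_a$ are symmetric. Let $G$ be the $qm\times m$ matrix obtained by stacking
$F_0,\tau^{-1}F_1,\dots,\tau^{-1}F_{q-1}$, and put $\widetilde A=GG^\top$. The first assertion holds because
$(\chi(\omega)\otimes I_m)^\top G=F(\omega)$.

\emph{(1) The cost of enlarging the coefficients.}
Let $W=\sum_{a\ge1}F_a^2$. Since $F_0^2+W=\E F^2=\bar A$, we have $0\preceq W\preceq\bar A$. The nonzero
eigenvalues of $\widetilde A$ are those of
\[
 Z=G^\top G=\bar A+(\tau^{-2}-1)W\preceq\tau^{-2}\bar A .
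\]
Convexity and operator monotonicity give
\begin{equation}\label{eq:cost}
 \tr\widetilde A^p-\tr\bar A^p
 \le p\tr\big(Z^{p-1}(Z-\bar A)\big)
 \le p\,\tau^{-4}\tr(\bar A^{p-1}W).
\end{equation}

\emph{(2) A trace inequality.}
For positive semidefinite $P,Q$, we claim that
\begin{equation}\label{eq:trace}
 (p-1)\tr\big(P^{2p-2}(P-Q)^2\big)\le\tr\big((Q^{2p-2}-P^{2p-2})(Q^2-P^2)\big).
\end{equation}
Expand both sides in orthonormal eigenbases of $P$ and $Q$. Each side is a sum over pairs of eigenvalues $u,v$,
weighted by the squared inner product of the corresponding eigenvectors. So it suffices to treat scalars
$u,v\ge0$, and we may assume $\mu=\max(u,v)>0$. The mean value theorem for $z\mapsto z^{p-1}$ yields
\[
 (v^{2p-2}-u^{2p-2})(v^2-u^2)\ge(p-1)\mu^{2p-4}(v^2-u^2)^2\ge(p-1)u^{2p-2}(u-v)^2 .
\]
This proves \eqref{eq:trace}.

\emph{(3) Paying with the noise.}
The function $\psi(s)=\E\tr A_s^p$ is convex on $[0,1]$, and $\psi(s)\ge\psi(0)$ by Jensen's inequality. Also,
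\[
 \E(F-\bar A^{1/2})^2=W+(F_0-\bar A^{1/2})^2\succeq W .
\]
Apply \eqref{eq:trace} with $P=\bar A^{1/2}$ and $Q=F(\omega)$, and average over $\omega$. Since
$\E(A-\bar A)=0$,
\[
 (p-1)\tr(\bar A^{p-1}W)
 \le\rho\,\E\tr\big((A_\rho^{p-1}-\bar A^{p-1})(A-\bar A)\big)
 =\frac\rho p\,\psi'(\rho).
\]
As $\rho\le1/2$, convexity gives
$\psi'(\rho)\le(\psi(1)-\psi(\rho))/(1-\rho)\le2(\psi(1)-\psi(0))$. Substituting in \eqref{eq:cost}, we obtain
\[
 \tr\widetilde A^p-\psi(0)\le\frac{2\rho}{\tau^4(p-1)}\big(\psi(1)-\psi(0)\big)\le\psi(1)-\psi(0).
\]
Since $\psi(1)=\E\tr A^p$, the lemma follows.
\end{proof}

The condition on $\rho$ does not involve the matrix size $m$. This matters because the size is multiplied by $q$
at each application.

\subsection{Iterating over the coordinates}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
Put $\lambda=\ln(enq/L)>1$ and $p=1+1/\lambda$. Then $\rho=\tau^4(p-1)/2$, so Lemma~\ref{lem:one} applies. Write
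$\chi_j=\chi(x_j)\otimes\dots\otimes\chi(x_1)\otimes I_r$, and let $T_\rho^{(i)}$ denote noise in coordinate
$i$.

\emph{The induction.}
We construct functions $A^{(j)}(x_{j+1},\dots,x_n)$ with values in $\PSD^{q^jr}$ such that
\begin{equation}\label{eq:induction}
 \chi_j^\top A^{(j)}\chi_j=T_\rho^{(1)}\cdots T_\rho^{(j)}A,
 \qquad
 \E\tr(A^{(j)})^p\le r .
\end{equation}
Start with $A^{(0)}=A$. Given $A^{(j)}$, fix $x_{j+2},\dots,x_n$ and apply Lemma~\ref{lem:one} in the variable
$x_{j+1}$. Call the resulting matrix $A^{(j+1)}(x_{j+2},\dots,x_n)$. We have
$\chi_{j+1}=(\chi(x_{j+1})\otimes I)\chi_j$, and $\chi_j$ does not depend on $x_{j+1}$. Hence the identity in
\eqref{eq:induction} passes to $j+1$. The inequality passes to $j+1$ by averaging over the fixed variables.

\emph{The square root.}
The matrix $A^{(n)}$ is constant. Write $A^{(n)}=GG^\top$, and split $G$ into blocks $G_\alpha$ of $r$ rows,
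indexed by $\alpha\in\{0,\dots,q-1\}^n$. Then
\[
 F(x)=\chi_n^\top G=\sum_\alpha\tau^{|\alpha|}\phi_\alpha(x)G_\alpha
\]
satisfies $FF^\top=T_\rho A$.

\emph{The tail.}
For $j\ge L$, the number $N_j$ of indices with $|\alpha|=j$ is at most $(enq/j)^j\le e^{\lambda j}$. Let $P_j$
be the coordinate projection onto the corresponding blocks. It has rank $rN_j$. By H\"older's inequality for
Schatten norms,
\[
 \sum_{|\alpha|=j}\|G_\alpha\|_\HS^2=\tr(P_jA^{(n)})
 \le(rN_j)^{1-1/p}\,r^{1/p}\le rN_j^{\,p-1}\le re^j .
\]
Parseval's identity and $e\tau^2\le1/2$ now give
$\|F-F^{\le L}\|_2^2\le r\sum_{j>L}(e\tau^2)^j\le r(e\tau^2)^L$.
\end{proof}

\subsection{Positivity after truncation}

\begin{proposition}\label{prop:truncate}
There is an absolute constant $0<c_0<1/2$ with the following property. For $1\le L\le n$, put
\[
 \rho=\frac{c_0}{\ln(enq/L)},\qquad \Pi g=(T_\rho g)^{\le2L}.
\]
Let $\mathcal J$ be finite, and let $S:\Omega^n\times\mathcal J\to[0,1]$ have psd rank at most $r$. Then there is
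a polynomial $h\ge0$ of degree at most $4L$, with $\|h\|_2\le r^22^{-L}$, such that
\[
 \Pi[S(\cdot,j)](x)\ge-h(x)\qquad\text{for all }x\in\Omega^n,\ j\in\mathcal J .
\]
\end{proposition}

\begin{proof}
Let $b=\max\{2,b_4,b_{16}\}$, with the constants of Fact~\ref{fact:bourgain}. Fix $\tau\le1/3$ with
$(e\tau^2)^{1/14}\le1/(8b^4)$, and put $c_0=\tau^4/2$.

By Lemma~\ref{lem:normal}, $S(x,j)=\tr(A(x)B_j)$ with $A\preceq I$ and $\tr B_j\le r$. Take $F$ from
Theorem~\ref{thm:root}, and put
\[
 G=F^{\le L},\qquad R=FF^\top-GG^\top=(F-G)F^\top+G(F-G)^\top .
\]

\emph{The remainder is small.}
At every point, $\|F\|_\HS^2=\tr T_\rho A\le r$. Hence $\|G\|_{16}\le b^L\sqrt r$ and
$\|F-G\|_{16}\le2b^L\sqrt r$. By H\"older's inequality,
\[
 \|F-G\|_8\le\|F-G\|_2^{1/7}\|F-G\|_{16}^{6/7}\le2b^L\sqrt r\,(e\tau^2)^{L/14}.
\]
Using Fact~\ref{fact:bourgain} once more,
\begin{equation}\label{eq:remainder}
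 \|R^{\le2L}\|_4\le b^{2L}\|F-G\|_8\big(\|F\|_8+\|G\|_8\big)
 \le4b^{4L}r\,(e\tau^2)^{L/14}\le r2^{-L}.
\end{equation}

\emph{The error is bounded by a polynomial.}
Since $GG^\top$ has degree at most $2L$, we have $\Pi A=GG^\top+R^{\le2L}$. The first summand is positive
semidefinite, so
\[
 \Pi[S(\cdot,j)](x)=\tr\big(\Pi A(x)B_j\big)\ge-r\|R^{\le2L}(x)\|_\HS .
\]
Put $\eta=r^22^{-L}$ and
\[
 h(x)=\frac\eta2+\frac{r^2}{2\eta}\|R^{\le2L}(x)\|_\HS^2 .
\]
This polynomial has degree at most $4L$ and is at least $r\|R^{\le2L}(x)\|_\HS$. By \eqref{eq:remainder},
$\|h\|_2\le\eta$.
\end{proof}

The pointwise form of this estimate is essential. A $k$-wise independent distribution may be supported on an
exponentially small part of $\Omega^n$. An arbitrary error that is small on average could be large there, but a
nonnegative polynomial of degree at most $k$ has the same mean under both distributions.

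\subsection{The two sandwiching polynomials}

For an additive map $V$, put $\bar V=\E V$ and $V_i(\omega)=\E[V(X)\mid X_i=\omega]$. Then
\begin{equation}\label{eq:additive}
 V(x)=\sum_{i=1}^nV_i(x_i)-(n-1)\bar V .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sandwich}]
Write $\|\cdot\|=\|\cdot\|_K$ and $m=\E f$. We may assume $m>0$. We have $\|\bar V\|\le m$ and
$\|V_i(\omega)\|\le qm$, so \eqref{eq:additive} gives $f\le2nqm$ everywhere.

Choose $\xi(x)\in K^\circ$ with $\ip{V(x)}{\xi(x)}=f(x)$, and consider
\[
 S(x,y)=Df(x)-\ip{V(x)}{\xi(y)}\qquad(x,y\in\Omega^n).
\]
Its entries lie in $[0,4Dnqm]$. By Lemma~\ref{lem:factor} and row scaling, its psd rank is at most $r+1$.

Put $L=\lfloor k/4\rfloor$, and take $\rho$ and $\Pi$ from Proposition~\ref{prop:truncate}. If $C_1$ is large
enough, then $L\ge k/8$, $1/\rho\le4\ell/c_0$, and
\[
 4Dnq\,(r+1)^22^{-L}\le\rho/2 .
\]
Apply the proposition to $S/(4Dnqm)$ and to its transpose, and undo the scaling. This gives nonnegative
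polynomials $h_1,h_2$ of degree at most $4L\le k$, with $\|h_i\|_2\le\rho m/2$, such that for all $x,y$,
\begin{align}
 D\,\Pi f(x)-\ip{\Pi V(x)}{\xi(y)}&\ge-h_1(x),\label{eq:rows}\\
 Df(x)-\ip{V(x)}{\Pi\xi(y)}&\ge-h_2(y).\label{eq:columns}
\end{align}
Additivity gives $\Pi V=\rho V+(1-\rho)\bar V$.

\emph{The upper polynomial.}
Setting $y=x$ in \eqref{eq:rows} shows that
\[
 f\le p_+:=\rho^{-1}(D\,\Pi f+m+h_1).
\]
The operator $\Pi$ preserves means and is a contraction on $L_2$. Therefore $\E p_+\le3Dm/\rho$ and
$\|p_+\|_2\le3D\|f\|_2/\rho$.

\emph{The lower polynomial.}
Choose $\xi_0\in K^\circ$ with $\ip{\bar V}{\xi_0}=\|\bar V\|$. Set $y=x$ in \eqref{eq:columns} and add the
inequality $Df\ge\ip V{\xi_0}$. This gives
\[
 f\ge p_-:=\frac1{2D}\big(\ip V{\Pi\xi+\xi_0}-h_2\big).
\]
The degree of $p_-$ is at most $\max\{2L+1,4L\}\le k$. Since $\Pi$ is self-adjoint,
\[
 \E\ip V{\Pi\xi}=\E\ip{\Pi V}\xi=\rho m+(1-\rho)\ip{\bar V}{\E\xi}\ge\rho m-\|\bar V\| .
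\]
Thus $\E p_-\ge\rho m/(4D)$. The bound $1/\rho\le4\ell/c_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
Pairwise independence gives $V_i(\omega)=\E[V(Y)\mid Y_i=\omega]$ and $\bar V=\E V(Y)$. By \eqref{eq:additive},
$\|V(x)\|_K\le2n\max\|V(Y)\|_K$ for every $x$. So $\Gamma$ is well defined and at most $2n$.

(1) Let $D>\min\{\ksdp_r(K),\ksdp_r(K^\circ)\}$. If $D\ge2n$, then $D\ge\Gamma$ and we are done. Otherwise
$Drnq\le r^3$, so Theorem~\ref{thm:sandwich} applies, and
\[
 \max\|V(Y)\|_K\ge\E p_-(Y)=\E p_-(X)\ge\frac{\E\|V(X)\|_K}{C_1D\ln(enq/k)} .
\]

(2) Let $p$ be a form of degree $2t\le k$ with distortion at most $D$. Then $p\circ V$ has degree at most $k$,
and
\[
 \big(\E\|V(X)\|_K\big)^{2t}\le\E p(V(X))=\E p(V(Y))\le D^{2t}\max\|V(Y)\|_K^{2t}.\qedhere
\]
\end{proof}

\section{The constructions: codes and a matroid}\label{sec:bodies}

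\subsection{Convex hulls of codes}

In this subsection $\Omega=\{\pm1\}$ and $V(x)=x$.

\begin{lemma}\label{lem:code}
Let $\mathcal C=-\mathcal C\subseteq\{\pm1\}^n$ support a $k$-wise independent random vector $Y$, with $k\ge2$.
Then $K=\conv\mathcal C$ is a body, and the ratio in Corollary~\ref{cor:criterion} satisfies
\[
 \Gamma\ge\sqrt{\frac n{2\ln|\mathcal C|}} .
\]
\end{lemma}

\begin{proof}
The covariance of $Y$ is the identity, so $K$ has nonempty interior. Clearly $\|Y\|_K\le1$. For each
$z\in\mathcal C$ we have $\E e^{s\ip Xz}\le e^{s^2n/2}$. The usual maximal inequality therefore gives
\[
 \E\|X\|_{K^\circ}=\E\max_{z\in\mathcal C}\ip Xz\le\sqrt{2n\ln|\mathcal C|}.
\]
Since $n=\ip XX\le\|X\|_K\|X\|_{K^\circ}$, Jensen's inequality yields $\E\|X\|_K\ge n/\E\|X\|_{K^\circ}$.
\end{proof}

For $n$ a power of two and $2\le k\le n$, let $\operatorname{Tr}:\F_n\to\F_2$ be the field trace and put
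\[
 \mathcal C_{n,k}=\Big\{\big((-1)^{\operatorname{Tr}g(a)}\big)_{a\in\F_n}:\ g\in\F_n[T],\ \deg g<k\Big\}.
\]
This is a dual BCH code. It is symmetric, because adding a constant of trace one changes every sign. A uniform
$g$ has independent uniform values at any $k$ points, and hence gives a $k$-wise independent codeword. As
$|\mathcal C_{n,k}|\le n^k$, its convex hull satisfies
\begin{equation}\label{eq:bch}
 \Gamma\ge\sqrt{\frac n{2k\ln n}} .
\end{equation}
These polytopes are the factors of $K_d$; see Appendix~\ref{app:assembly}. For constant distortion we use
asymptotically good codes instead.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For every sufficiently small $\eta>0$, Justesen's construction~\cite{Jus} gives explicit binary linear codes of
infinitely many lengths $d$, with rate at least $1-\eta$ and minimum distance greater than $\eta^3d$. A uniform
word of the dual code is $k$-wise independent for $k=\lfloor\eta^3d\rfloor$.

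Let $\mathcal C$ consist of the dual codewords and their negatives. It is a linear code with at most
$2^{\eta d+1}$ words. For large $d$, Lemma~\ref{lem:code} gives $\Gamma\ge1/(2\sqrt\eta)$.
Corollary~\ref{cor:criterion}, with $r=\lfloor e^{k/(3C_1)}\rfloor\ge2d$, then gives
\[
 \ksdp_r(\conv\mathcal C)\ge\frac c{\sqrt\eta\,\ln(1/\eta)} .
\]
Choose $\eta$ so that this exceeds $D$, and use monotonicity in $r$.
\end{proof}

\subsection{Graphs of polynomials have small rank}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Take $\Omega=\F_q$ and $n=q$, and index the coordinates by $a\in\F_q$. Let $V(x)\in\R^{q^2}$ be the indicator
vector of the graph $\{(a,x_a):a\in\F_q\}$. This map is additive. By \eqref{eq:matroidnorm}, $\|V(x)\|$ is the
rank of the graph in $\mathcal M_{q,k}$.

\emph{Polynomial graphs.}
Let $Y_a=g(a)$, where $g$ is a uniform polynomial of degree less than $k$. Then $Y$ is $k$-wise independent. The
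rank of its graph is the dimension of the span of the functions $a\mapsto a^ig(a)^j$, for $i<H$ and $j<J$. Each
is a polynomial of degree at most $H-1+(k-1)(J-1)<2H$. Hence $\|V(Y)\|\le2H$.

\emph{Random graphs.}
We reveal $HJ\le q/2$ coordinates of $X$, one at a time. Before each step, fewer than $HJ$ points have been
revealed. So there is a nonzero polynomial
\[
 P(a,b)=\sum_{j<J}P_j(a)b^j,\qquad\deg P_j<H,
\]
that vanishes at all of them. Some $P_j$ is nonzero and has fewer than $H$ roots. More than $q/2\ge H$
coordinates are unrevealed, so we can choose an unrevealed $a$ for which $P(a,\cdot)$ is a nonzero polynomial.

Reveal $X_a$. Conditionally on the past, $P(a,X_a)\ne0$ with probability at least $1-J/q\ge1/2$. In that event
the vector assigned to $(a,X_a)$ lies outside the span of the earlier vectors, and the rank increases. Thus
$\E\|V(X)\|\ge HJ/2$.

\emph{Distortion.}
The two estimates give $\Gamma\ge J/4\ge c\sqrt{q/k}$. Since $nq=d=q^2$, Corollary~\ref{cor:criterion} gives
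both distortion bounds.

\emph{The independence polytope.}
Let $\mathcal P$ be the independence polytope. Then
\[
 K_{q,k}^\circ=\{\xi:\ \text{there is }y\in\mathcal P\text{ with }|\xi_z|\le y_z\text{ for all }z\}.
\]
If $\mathcal P$ is a shadow of size $r$, then $K_{q,k}^\circ$ is a shadow of size $r+2d$. For
$k=\lfloor c_2q/\ln^2q\rfloor$ with $c_2$ small enough, the first distortion bound exceeds $1$. Therefore
$r+2d>e^{ck}$, which gives the last assertion for large $q$.
\end{proof}

\section{Discussion}\label{sec:discussion}

\paragraph{What the proof teaches.}
Size and degree are related through averages. The cross-polytope has a small lift and no good low-degree form,
yet bounded independence predicts its mean norm. Theorem~\ref{thm:sandwich} shows that every body with a small
lift behaves in this way. The matroid norm does not, because Gaussian elimination over $\F_q$ detects a
dependence that no low-degree polynomial sees. That norm is nevertheless convex and efficiently computable.

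\paragraph{The logarithmic factors.}
The factor $\ell=\ln(enq/k)$ enters through the choice of Schatten exponent, which must offset the number of
Fourier indices at each degree. We do not know whether it can be replaced by an absolute constant. The other
logarithms in Theorem~\ref{thm:main} come from the size of the BCH codes, from the product over scales, and from
Barvinok's upper bound. We have not determined the exact order of $\sup_K\ksdp_r(K)$.

\paragraph{Efficient norms: one quarter or one half?}
The polytope $K_d$ reaches the exponent $1/2$, but we know no efficient algorithm for its norm. The matroid norm
reaches $1/4$. It remains open whether a single polynomial-time family of norms can force distortion
$d^{1/2-o(1)}$ for all shadows of polynomial size.

\paragraph{From forms to lifts.}
Our hard bodies are also hard for forms, so they leave the converse comparison open. Does every norm that is the
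root of a convex form of bounded degree have a constant-factor shadow of polynomial size? The argument of
Corollary~\ref{cor:criterion} cannot refute this, since such a norm already has $\Gamma\le1$.

\paragraph{AI disclosure.}
This paper was written by an AI model and has not been refereed.

\appendix
\section{Deferred proofs}\label{app:proofs}

\subsection{Factorization and normalization}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
The conclusion is symmetric in $K$ and $K^\circ$, so assume $K\subseteq Q=\pi(\PSD^r\cap\mathcal L)\subseteq DK$.
Restrict to matrices supported on the sum of the ranges of the members of $\PSD^r\cap\mathcal L$. We may then
assume that $\mathcal L$ contains a positive definite matrix.

The program $\sup\{\ip{\pi(Z)}{\xi_j}:Z\succeq0,\ Z\in\mathcal L\}$ is strictly feasible and has value at most
$D$. By semidefinite duality there are $B_j\succeq0$ and $\beta_j\ge0$ with
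\[
 D-\ip{\pi(Z)}{\xi_j}=\tr(ZB_j)+\beta_j\qquad(Z\in\mathcal L).
\]
Choose a feasible $Z_i$ with $\pi(Z_i)=u_i$. The matrices $Z_i\oplus1$ and $B_j\oplus\beta_j$ form the required
factorization.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
We may assume that the matrix is nonzero. Compress all factors to the sum of the ranges of the $A_i$, and let
$A_*$ maximize the determinant on $\conv\{A_i\}$. Then $A_*\succ0$. Replace $A_i$ by
$A_*^{-1/2}A_iA_*^{-1/2}$ and $B_j$ by $A_*^{1/2}B_jA_*^{1/2}$, so that $A_*=I$.

The derivative of $\ln\det$ at $I$ in the direction $A_i-I$ is nonpositive, so $\tr A_i\le r$. Also,
$\tr B_j=\tr(A_*B_j)$ is a convex combination of entries of the matrix, and is at most $1$. Now use $A_i/r$ and
$rB_j$, padded with zeros.
\end{proof}

\subsection{Assembly of the size law}\label{app:assembly}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be the largest power of two with $n\log_2n\le d$. Then $n\ge cd/\ln d$. Define
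\[
 K_d=[-1,1]^{d-n\log_2n}\times\prod_{k\in\{2,4,8,\dots,n\}}\conv\mathcal C_{n,k}.
\]
A product of linear codes is a linear code, so this is an explicit symmetric code polytope. If $V$ includes
$\{\pm1\}^n$ as the factor with index $k$, then $\|V(x)\|_{K_d}$ is the norm of that factor, and \eqref{eq:bch}
applies.

\emph{Shadows.}
Given $r\ge8(d+1)$, let $k\ge2$ be the least power of two with $k\ge3C_1\ln r$. If $k>n$, the claimed lower bound
is at most $1$ for a small enough $c$. Otherwise, Corollary~\ref{cor:criterion} gives
\[
 \ksdp_r(K_d)\ge\frac1{C_1\ln(2en/k)}\sqrt{\frac n{2k\ln n}}\ge\frac c{\ln^2d}\sqrt{\frac d{\ln r}} .
\]

\emph{Forms.}
Let $k$ be the least power of two with $k\ge2t$. The claim is again trivial if $k>n$. Otherwise,
$\knn_t(K_d)\ge\sqrt{n/(2k\ln n)}\ge\frac c{\ln d}\sqrt{d/t}$.

\emph{The upper bound.}
Put $t=\lfloor\ln r/\ln(8(d+1))\rfloor$, so that $1\le t\le d$ and $8\binom{d+t}t\le8(d+1)^t\le r$.
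Fact~\ref{fact:barvinok} applies with $D=6\binom{d+t}t^{1/(2t)}\le6\sqrt{2ed/t}$. The polytope $DP$ is a shadow
of size $r$ between $K$ and $DK$, and $D\le C\sqrt{d\ln d/\ln r}$.
\end{proof}

\subsection{The injective norm}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Take $\Omega=\{\pm1\}$, $n=N^3$ and $V(x)=x$. Let $D>\ksdp_r(B_N)$ and $k=\lceil4C_1\ln r\rceil$. We may assume
$D\le N$ and $k\le N$, since otherwise the claim holds for a small enough $c$. Then $Drnq\le r^4$, so
Theorem~\ref{thm:sandwich} applies.

\emph{Independent signs.}
The injective norm is at most four times the maximum over triples from a $1/4$-net of the sphere. There is such
a net with at most $9^N$ points, and each resulting linear form in $X$ is $1$-subgaussian. Hence
$\|f\|_2\le C\sqrt N$ and $\|p_+\|_2\le CD\sqrt N\ln N$.

\emph{Planted signs.}
We use the standard spiked tensor calculation~\cite{HKPRSS,KWB}. Let $u,v,w\in\{\pm1\}^N$ be independent and
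uniform, and put
\[
 \theta=u\otimes v\otimes w,\qquad\beta=(2e\sqrt k\,N^{3/2})^{-1/2}.
\]
Given $\theta$, let $Y$ have independent sign entries with mean $\beta\theta$. Testing against
$\theta/N^{3/2}$ gives $\E f(Y)\ge\beta N^{3/2}\ge cN^{3/4}k^{-1/4}$.

Let $\nu$ be the density of $Y$ with respect to $X$, and let $\theta'$ be an independent copy of $\theta$. The
Fourier coefficient of $\nu$ at a set $U$ of entries is $\beta^{|U|}\E\prod_{z\in U}\theta_z$. Adding the
nonnegative terms that correspond to tuples with repeated entries, we get
\[
 \|\nu^{\le k}\|_2^2\le\sum_{j=0}^k\frac{\beta^{2j}}{j!}\,\E\ip\theta{\theta'}^j
 \le1+\sum_{j=1}^k\frac{\beta^{2j}(jN)^{3j/2}}{(j/e)^j}
 \le1+\sum_{j\ge1}2^{-j}=2 .
\]
The second inequality applies Khintchine's bound $\E|\ip u{u'}|^j\le(jN)^{j/2}$ to each of the three factors.

\emph{Comparison.}
Since $p_+$ has degree at most $k$,
\[
 cN^{3/4}k^{-1/4}\le\E p_+(Y)=\E\big[p_+\,\nu^{\le k}\big]\le\sqrt2\,\|p_+\|_2\le CD\sqrt N\ln N .
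\]
Rearranging proves the theorem.
\end{proof}

\end{document}
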